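\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\w}{\mathbf{w}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\N}{\mathsf{N}}
\newcommand{\ptt}{p_{2\to2}}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Adj}{Adj}
\DeclareMathOperator{\dist}{dist}
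\DeclareMathOperator{\Id}{Id}

\begin{document}
\title{Weighted-nonamenability and nonuniqueness of heavy clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a closed nonunimodular group act quasi-transitively on a graph. We prove that if the graph is weighted-nonamenable, then Bernoulli bond percolation on it has a phase with infinitely many heavy clusters, that is, $p_h<p_u$. This settles a conjecture of Hutchcroft, which Terlov and Tim\'ar had proved after a quasi-isometric change of the graph. More precisely, we show that $p_t=p_h<\ptt\le p_u$, where $p_t$ is the tiltability threshold and $\ptt$ is the $\ell^2$ boundedness threshold. We also find, up to constant factors, the tilted susceptibility below $p_h$ and the tail of the weight of a cluster at $p_h$. Together with the recent solution of the unimodular case by OpenAI, this shows that a transitive graph has $p_h=p_u$ exactly when it is weighted-amenable.
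\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Benjamini and Schramm \cite{BS96} conjectured in 1996 that percolation on a nonamenable quasi-transitive graph has a phase with infinitely many infinite clusters. Hutchcroft \cite{Hut20} proved this for graphs on which a nonunimodular group acts quasi-transitively, and a recent preprint of OpenAI \cite{OAI26} treats the remaining graphs.

The nonunimodular case contains a second nonuniqueness problem. Here the vertices carry weights, and the total weight of an infinite cluster may be finite or infinite. The clusters produced by Hutchcroft's theorem have finite weight. However, it is the clusters of infinite weight that behave like the infinite clusters on a Cayley graph \cite{HPS99,Tim06,Tan19,TT25}. In this paper we determine when there is a phase with infinitely many of them.

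\subsection{Weights and percolation thresholds}
Throughout, $G=(V,E)$ is an infinite, connected, locally finite graph, $o$ is a fixed vertex, and $\Gamma$ is a closed subgroup of $\Aut(G)$ with finitely many orbits on $V$. With $\Gamma_x$ denoting the stabilizer of $x$, the \textbf{relative weight function} is
\[
\w^y(x):=|\Gamma_x y|/|\Gamma_y x|.
\]
It is $\Gamma$-invariant and satisfies $\w^x(y)\w^y(z)=\w^x(z)$. The group $\Gamma$ is \textbf{unimodular} if $\w^o$ is constant on each orbit. A set $U\subseteq V$ is \textbf{heavy} if $\w^o(U):=\sum_{x\in U}\w^o(x)$ is infinite. The graph is \textbf{$\w$-amenable} (weighted-amenable) if $\w^o(\partial_VU)/\w^o(U)$ can be made arbitrarily small by finite sets $U$, where $\partial_V$ is the outer vertex boundary. By \cite[Theorem 3.9]{BLPS99}, this happens exactly when $\Gamma$ is an amenable group.

Let $\pr_p$ be the law of Bernoulli$(p)$ bond percolation, $K_x$ the cluster of $x$, and $T_p(x,y):=\pr_p(x\lra y)$. The thresholds for the existence of an infinite cluster, of a heavy cluster, and of a unique infinite cluster are denoted by $p_c$, $p_h$ and $p_u$. For $p\in(p_h,p_u)$ there are a.s.\ infinitely many heavy clusters \cite{HPS99}. We also use the \textbf{tilted susceptibility} and two thresholds from \cite{Hut19a,Hut20}:
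\[
\chi_p:=\sum_{x\in V}T_p(o,x)\sqrt{\w^o(x)},\qquad
p_t:=\sup\{p:\chi_p<\infty\},\qquad
\ptt:=\sup\{p:\|T_p\|<\infty\}.
\]
Here $\|\cdot\|$ is the operator norm on $\ell^2(V)$ with counting measure. It is shown in these papers that
\begin{equation}\label{eq:order}
p_c\le p_t\le p_h\le p_u\qquad\text{and}\qquad p_t\le\ptt\le p_u .
\end{equation}

\subsection{Weighted-amenability and the heavy nonuniqueness phase}
Our subject is the following conjecture.

\begin{conj}[{\cite[Conjecture 8.5]{Hut20}, \cite[Conjecture 6.2]{TT25}}]\label{conj}
Suppose that $\Gamma$ is transitive. Then $p_h<p_u$ if and only if $G$ is $\w$-nonamenable.
\end{conj}

Hutchcroft posed it for nonunimodular groups, in terms of the subgraphs spanned by the levels of $\w$. The form above is due to Terlov and Tim\'ar \cite{TT25}. Their Theorem 1.4, combined with a result of Tim\'ar \cite{Tim06}, gives $p_h=p_u$ for $\w$-amenable graphs \cite[Corollary 6.3]{TT25}. In the other direction they proved a relaxation in the manner of \cite{PSN00}: if $G$ is $\w$-nonamenable, then $p_h<p_u$ holds on \emph{some} $\Gamma$-invariant graph quasi-isometric to $G$ \cite[Theorem 1.7]{TT25}. For the graph $G$ itself the inequality had been checked in examples \cite[Section 8]{Hut20}, \cite{CCT26}, and the general case is listed as open in \cite{CCT26}. We prove it in a stronger form.

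\begin{thm}\label{thm:main}
Suppose that $\Gamma$ is quasi-transitive and nonunimodular, and that $G$ is $\w$-nonamenable. Then
\[
p_t=p_h<\ptt\le p_u .
\]
\end{thm}

For unimodular $\Gamma$ we have $p_h=p_c$, and the conjecture is that of Benjamini and Schramm. This case is covered by the following result.

\begin{thm}[{\cite[Theorem 1.1]{OAI26}}]\label{thm:OAI}
Bernoulli bond percolation on a nonamenable quasi-transitive graph satisfies $p_c<\ptt\le p_u$.
\end{thm}

Theorem~\ref{thm:OAI} does not locate $p_h$ when $\Gamma$ is nonunimodular, since then $p_c<p_h$ by \cite{Hut20}. We use it only for the unimodular case of the next corollary.

\begin{cor}\label{cor:dich}
Conjecture~\ref{conj} is true. More precisely, suppose that $\Gamma$ is transitive.
\begin{enumerate}
\item If $G$ is $\w$-nonamenable, then $p_t=p_h<\ptt\le p_u$.
\item If $G$ is $\w$-amenable, then $p_t=\ptt\le p_h=p_u$.
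\end{enumerate}
\end{cor}

In particular, whether $p_h<p_u$ holds depends only on the group $\Gamma$, which answers the first part of \cite[Question 6.5]{TT25}. As a concrete case, $p_h<p_u$ holds on the product of the grandparent graph $\mathrm{GP}(2)$ with the $d$-regular tree for every $d\ge3$. This was known for $d\ge18$ \cite{CCT26}.

The equalities involving $p_t$ come from a general identity.

\begin{thm}\label{thm:min}
For every closed quasi-transitive $\Gamma$ we have $p_t=\min\{p_h,\ptt\}$.
\end{thm}

\subsection{Critical behavior}
Terlov and Tim\'ar showed that a $\w$-nonamenable transitive graph has no heavy cluster at $p_h$ \cite[Theorem 1.8]{TT25}. In the nonunimodular case we obtain a sharp quantitative version. We write $f\asymp g$ if $f/g$ lies between two positive constants that depend only on $(G,\Gamma)$.

\begin{thm}\label{thm:crit}
Suppose that $\Gamma$ is quasi-transitive and nonunimodular.
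\begin{enumerate}
\item\label{crit1} We have $\pr_{p_t}\bigl(\w^o(K_o)\ge s\bigr)\asymp s^{-1/2}$ for $s\ge1$.
\item\label{crit2} If $G$ is $\w$-nonamenable, then the same estimate holds at $p_h$, and $\chi_p\asymp(p_h-p)^{-1}$ for $p<p_h$.
\end{enumerate}
\end{thm}

\subsection{The method and its sources}
We regard the logarithm of the weight as a height. The proof of Theorem~\ref{thm:main} has three steps.

The first step bounds, at $p_t$, the expected number of vertices that a cluster in a lower half-space has on the boundary of that half-space. We extend each such vertex by an upward path of nearly optimal probability and compare the result with a supermultiplicative bound. Supermultiplicativity in the height, and bootstrapping through tree-graph inequalities, are taken from \cite{Hut20}. The use of local endpoint maps, and of gluing independent configurations at a cost counted by pivotal edges, was prompted by the proof strategy of \cite{OAI26}. Our gluing lemma serves as a weak substitute for the inequality conjectured by Kozma and Nitzan \cite{KN24}; see \cite{Gou26} for an account of its recent proof.

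The second step is a renewal argument. Connections that leave a slab through a single vertex factor into irreducible pieces, as Kesten's self-avoiding bridges do \cite{Kes63}. Nonamenability makes the operator norm of these pieces smaller than their tilted mass. The first step lets us pass to arbitrary crossings of slabs, and the Hammersley--Welsh decomposition \cite{HW62} then bounds $\|T_{p_t}\|$. That decomposition was brought to nonunimodular graphs by Hutchcroft \cite{Hut19b}, and to percolation on them by Hutchcroft and Pan \cite{HP24}. A gap between operator norm and mass is also what drives \cite{OAI26}, where it is produced by a different method.

The third step is a mean-field inequality of Aizenman--Newman type \cite{AN84}, with constants that are uniform over finite unions of levels. It identifies $p_t$ with $p_h$.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} sets up invariant kernels, a height function, and the percolation inequalities we need. The three steps occupy Sections~\ref{sec:half}, \ref{sec:bridge} and~\ref{sec:trans}. The results stated above are assembled at the end of Section~\ref{sec:trans}, and Section~\ref{sec:next} lists some open questions.

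\section{Preliminaries}\label{sec:prelim}

The letters $c$ and $C$ denote positive constants that depend only on $(G,\Gamma)$ and may change from line to line.

\subsection{Invariant kernels}
A \textbf{kernel} is a function $F:V\times V\to[0,\infty]$. Kernels are multiplied as matrices and compared entrywise, and $F^*$ is the transpose of $F$. The norm $\|F\|\in[0,\infty]$ is increasing in $F$. A kernel is \textbf{invariant} if $F(\gamma x,\gamma y)=F(x,y)$ for all $\gamma\in\Gamma$.

Let $o_1,\dots,o_\nu$ represent the orbits of $\Gamma$. The Tilted Mass Transport Principle \cite[Section 3]{BLPS99} states that for invariant $F$,
\begin{equation}\label{eq:TMTP}
\sum_{y\in\Gamma o_j}F(o_i,y)=\sum_{x\in\Gamma o_i}F(x,o_j)\,\w^{o_j}(x).
\end{equation}
Applying this to $F^*$ and summing over $i$ and $j$ gives
\begin{equation}\label{eq:column}
\sum_j\sum_{x\in V}F(x,o_j)=\sum_i\sum_{y\in V}F(o_i,y)\,\w^{o_i}(y).
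\end{equation}
Define a $\nu\times\nu$ matrix $\wh F$ and the \textbf{tilted mass} $\M(F)$ by
\[
\wh F_{ij}:=\sum_{y\in\Gamma o_j}F(o_i,y)\sqrt{\w^{o_i}(y)},\qquad \M(F):=\sum_{i,j}\wh F_{ij}.
\]

\begin{lem}\label{lem:mass}
Let $F$ and $F'$ be invariant kernels.
\begin{enumerate}
\item\label{mass1} We have $\wh{FF'}=\wh F\,\wh{F'}$ and $\wh{F^*}=(\wh F)^*$. Hence $\M(F^*)=\M(F)$ and $\M(FF')\le\M(F)\M(F')$. Equality holds in the latter if $F$ and $F'$ are supported on $O\times O$ for a single orbit $O$.
\item\label{mass2} We have $\|F\|\le\M(F)$.
\item\label{mass3} If $F=F^*$, then $\M(F)\le\sum_i\sum_yF(o_i,y)$.
\end{enumerate}
\end{lem}
\begin{proof}
The product rule follows from the cocycle identity. The transpose rule is \eqref{eq:TMTP} for the kernel $F(x,y)\sqrt{\w^x(y)}$. Part~\eqref{mass2} is the Schur test with the function $\sqrt{\w^o}$. Part~\eqref{mass3} follows from \eqref{eq:column} and $2\sqrt{\w}\le1+\w$.
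\end{proof}

\subsection{A height function}
If $\Gamma$ is transitive, the next lemma holds with $q=\max_{y\sim o}\w^o(y)$ and $h=\log_q\w^o$. In general a correction on each orbit is needed. Given $h:V\to\bR$, a path is \textbf{ascending} if $h$ increases by exactly $1$ at each of its steps.

\begin{lem}\label{lem:height}
Suppose that $\Gamma$ is nonunimodular. There are $q>1$, a function $h:V\to\bR$, an orbit $O$ and an integer $m_0\ge1$ with the following properties.
\begin{enumerate}
\item\label{h1} The function $h-\log_q\w^o$ is constant on each orbit.
\item\label{h2} For every $x$ we have $\max_{y\sim x}h(y)=h(x)+1$.
\item\label{h3} Every vertex of $O$ is the start of an ascending path of length $m_0$ that ends in $O$, and the end of one that starts in $O$.
\end{enumerate}
\end{lem}
\begin{proof}
Form a finite directed multigraph whose vertices are the orbits of vertices and whose arcs are the orbits of oriented edges. Give the arc of $(x,y)$ the gain $\log\w^x(y)$. This multigraph is strongly connected, and its walks lift to $G$. Let $\log q$ be the largest mean gain of a cycle. It is positive by nonunimodularity. Fix an optimal cycle, let $m_0$ be its length, and let $O$ be one of its vertices.

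Let $h(x)$ be the maximum of $\log_q\w^o(y)-k$ over all walks from $x$ to a vertex $y\in O$, where $k\ge0$ is the length of the walk. Erasing a closed subwalk in the multigraph does not decrease this quantity. So the maximum exists, \eqref{h1} holds, and $h=\log_q\w^o$ on $O$. Appending the optimal cycle does not change the quantity, so the maximum is attained with $k\ge1$. This gives \eqref{h2}. A lift of the optimal cycle raises $h$ by $m_0$ in $m_0$ steps and is therefore ascending. Since $\Gamma$ is transitive on $O$, \eqref{h3} follows.
\end{proof}

Thus height differences are $\Gamma$-invariant, $\w^x(y)\asymp q^{h(y)-h(x)}$, and the heights of neighbors differ by at most $1$. For $b\in\bR$ define the \textbf{lower half-space} and its top \textbf{layer} by
\[
V_b:=\{x:h(x)\le b\},\qquad L_b:=V_b\setminus V_{b-1}.
\]
Fix $r_0\ge1$ such that every ball of radius $r_0$ meets every orbit.

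\begin{lem}\label{lem:connect}
Suppose that $\Gamma$ is nonunimodular. There is an integer $r$ such that for every $x\in V$ there are self-avoiding paths of length at most $r$ of the following kinds:
\begin{enumerate}
\item\label{con1} from $x$ to any prescribed orbit, with $h\ge h(x)$ along the path;
\item\label{con2} from some $x'\in O$ to $x$, with $h\ge h(x')$ along the path;
\item\label{con3} from $x$ to some $x'\in O\setminus\{x\}$, with $h>h(x)$ except at $x$, and $h\le h(x')-1$ except at $x'$.
\end{enumerate}
\end{lem}
\begin{proof}
For \eqref{con1}, ascend $r_0$ steps and then walk to the orbit in at most $r_0$ steps. For \eqref{con2}, walk from $x$ to $O$ in at most $r_0$ steps, descend $m_0r_0$ steps using Lemma~\ref{lem:height}\eqref{h3}, and reverse the walk. For \eqref{con3}, ascend $r_0+1$ steps, walk to $O$ in at most $r_0$ steps, and ascend $m_0(2r_0+1)$ steps to a vertex of $O$. In each case erase the loops.
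\end{proof}

\subsection{Percolation inequalities}
We use the Harris and BK inequalities freely \cite{Gri99}. The Harris inequality gives $\chi_p\asymp\M(T_p)$. For $U\subseteq V$, let $T_p^U(x,y)$ be the probability that $x$ and $y$ are joined by an open path with all vertices in $U$. It is increasing and left-continuous in $p$. We omit the subscript $p$ when it is clear. The tree-graph inequality \cite{AN84} reads
\begin{equation}\label{eq:tree}
\pr(x\lra y\text{ and }x\lra y'\text{ in }U)\le\sum_zT^U(x,z)\,T^U(z,y)\,T^U(z,y').
\end{equation}

Let $\Adj$ be the adjacency matrix of $G$. Sprinkling and the BK inequality give, for $0<s\le1-p$,
\begin{equation}\label{eq:sprinkle}
T_{p+s}\le\sum_{k\ge0}\Bigl(\frac{s}{1-p}\Bigr)^kT_p(\Adj T_p)^k ;
\end{equation}
see \cite[Lemma 2.4]{Hut19a}. Hence $p<\ptt$ whenever $p<1$ and $\|T_p\|<\infty$. Applying $\M$ instead of the norm, we see that $p_t>0$, and that if $p_t<1$ then
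\begin{equation}\label{eq:diverge}
\M(T_p)\ge\frac{1-p}{\M(\Adj)(p_t-p)}\quad\text{for }p<p_t,\qquad\text{and}\qquad\M(T_{p_t})=\infty .
\end{equation}

\begin{obs}\label{obs:switch}
Let $\omega,\omega'$ be independent Bernoulli$(p)$ configurations, let $U\subseteq V$, and let $K$ be the union of the $\omega$-clusters that meet $U$. Let $\omega''$ agree with $\omega$ on the edges touching $K$, and with $\omega'$ elsewhere. Then $\omega''$ has law $\pr_p$, and $K$ is also the union of the $\omega''$-clusters that meet $U$. Indeed, exploring $K$ from $U$ reveals exactly the edges that touch $K$.
\end{obs}

The next lemma is a weighted form of Hutchcroft's universal tightness theorem \cite{Hut21}, and its proof is an adaptation of his.

\begin{lem}\label{lem:tight}
Consider Bernoulli bond percolation on any countable graph. Let $\mu$ be a finitely supported nonnegative function on the vertices, viewed as a measure, and put $\sigma^2:=\sum_{y,y'}\mu(y)\mu(y')\pr(y\lra y')$. Then every vertex $x$ satisfies
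\[
\E\bigl[\mu(K_x)^2\bigr]\le11\,\sigma\,\E\bigl[\mu(K_x)\bigr].
\]
\end{lem}
\begin{proof}
We may assume that $\sigma>0$. Put $Y:=\mu(K_x)$ and $m:=2\sigma$. Since $\sigma^2$ is the expected sum of the squared masses of the clusters, the probability that some cluster has mass at least $m$ is at most $1/4$.

Suppose that $Y>t+2m$ with $t\ge0$. Take a finite open tree of mass $Y$ rooted at $x$. Among the vertices whose subtree has mass at least $m$, let $v$ be farthest from $x$. Each subtree rooted at a child of $v$ has mass less than $m$. Starting from $\{v\}$, attach these subtrees one at a time until the mass is at least $m$. The attached subtrees have total mass less than $2m$, so removing them from the original tree leaves a tree of mass greater than $t$ that contains $x$. The two trees obtained are edge-disjoint.

By the BK inequality, $\pr(Y>t+2m)\le\frac14\pr(Y>t)$. Integrating against $2t\,dt$ gives $\E[(Y-2m)_+^2]\le\frac14\E[Y^2]$. The claim follows from $Y^2\le(Y-2m)_+^2+4mY$.
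\end{proof}

\section{Clusters in a half-space}\label{sec:half}

In this section $\Gamma$ is nonunimodular, and may be amenable or not. For $b\ge h(x)$ let
\[
A(x,b):=\{y\in L_b:x\lra y\text{ in }V_b\},\qquad a_p(x,b):=\E_p|A(x,b)| .
\]
Our goal is the following estimate.

\begin{thm}\label{thm:half}
For all $p\le p_t$, $x\in V$ and $b\ge h(x)$ we have $a_p(x,b)\le Cq^{-(b-h(x))/2}$.
\end{thm}

The content of the theorem is that $C$ does not depend on $p$. To see this, define
\[
\varphi(t):=\max_xq^{t/2}a_p(x,h(x)+t),\qquad D:=\sup_{t\ge0}\varphi(t).
\]
Then $1\le D\le C\M(T_p)$, so $D$ is finite for $p<p_t$. We will prove a self-improving inequality for $D$.

\subsection{Tree-graph bounds}
Let $H(x,y):=T^{V_{h(y)}}(x,y)$, which vanishes unless $h(x)\le h(y)$. For an integer $m\ge0$, let $H_m$ be the restriction of $H$ to the pairs with $h(y)-h(x)\in(m-1,m]$. These kernels are invariant, and
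\begin{equation}\label{eq:Hm}
\M(H_m)\le C\varphi(m)\le CD .
\end{equation}
Cutting a path at a highest vertex and using the BK inequality gives
\begin{equation}\label{eq:peak}
T^{V_b}(x,z)\le\sum_{v\in V_b}H(x,v)H(z,v),\qquad T\le HH^* .
\end{equation}
We measure the size of the paths from $x$ to $L_b$ by the random variable
\[
W(x,b):=\sum_zq^{-(b-h(z))/4},
\]
where the sum runs over the vertices $z$ that lie on some open self-avoiding path in $V_b$ from $x$ to $L_b$.

\begin{lem}\label{lem:moments}
Suppose that $D<\infty$, and let $t=b-h(x)\ge0$. For every integer $i\ge0$,
\begin{equation}\label{eq:bulk}
\sum_{z\in L_{b-i}}T^{V_b}(x,z)\le CD^2(i+1)\,q^{(i-t)/2}.
\end{equation}
Moreover, $\E\bigl[|A(x,b)|^2\bigr]\le CD^4q^{-t/2}$ and $\E\, W(x,b)\le CD^3q^{-t/2}$.
\end{lem}
\begin{proof}
For $z\in L_{b-i}$, the first inequality in \eqref{eq:peak} bounds $T^{V_b}(x,z)$ by the sum of $(H_mH_{m'}^*)(x,z)$ over the pairs with $m'\le i+1$ and $t-i-2<m-m'<t-i+1$. There are at most $3(i+2)$ such pairs, and each product has tilted mass at most $CD^2$. Since $\w^x(z)\asymp q^{t-i}$, we get \eqref{eq:bulk}.

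By \eqref{eq:tree} and the BK inequality, respectively,
\[
\E\bigl[|A(x,b)|^2\bigr]\le\sum_{z\in V_b}T^{V_b}(x,z)\,a(z,b)^2,\qquad
\E\, W(x,b)\le\sum_{z\in V_b}T^{V_b}(x,z)\,a(z,b)\,q^{-(b-h(z))/4}.
\]
Now use \eqref{eq:bulk} and the bound $a(z,b)\le Dq^{-i/2}$ for $z\in L_{b-i}$, and sum over $i$.
\end{proof}

\subsection{The cost of climbing}
Let $\pi_p(x,t)$ be the probability that $x$ is joined to $\{h\ge h(x)+t\}$ by an open path in $\{h\ge h(x)\}$. Put $\pi_p(t):=\min_x\pi_p(x,t)$.

The set of vertices at which such paths first enter $\{h\ge h(x)+n\}$ is determined by edges with an endpoint of height less than $h(x)+n$. The corresponding event from any of these vertices uses none of those edges. Hence $\pi_p(n+m)\ge\pi_p(n)\pi_p(m)$. By Fekete's lemma, for $p>0$ there is a finite $\alpha(p)$ with
\[
q^{-\alpha(p)}=\lim_{n\to\infty}\pi_p(n)^{1/n}=\sup_{n\ge1}\pi_p(n)^{1/n}.
\]
If $p<p_t$, then $\pi_p(n)\le C\M(T_p)q^{-n/2}$, so $\alpha(p)\ge1/2$. Since $\pi_p(1)\ge p$, it follows that
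\begin{equation}\label{eq:pt<1}
p_t\le q^{-1/2}<1 .
\end{equation}
Define
\[
\alpha:=\inf_{0<p<p_t}\alpha(p)\in[1/2,\infty).
\]

\begin{lem}\label{lem:climb}
For $p\in[p_t/2,p_t)$, $x\in V$ and $t\ge0$,
\[
\pr_p\bigl(x\lra\{h\ge h(x)+t\}\bigr)\le C\M(T_p)\,q^{-\alpha t}.
\]
\end{lem}
\begin{proof}
Lemma~\ref{lem:connect}\eqref{con1} and the Harris inequality give $p^r\pi_p(z,t)\le\pi_p(\lfloor t\rfloor)$ for every $z$. So $\pi_p(z,t)\le Cq^{-\alpha t}$. Cut the path at a lowest vertex $z$. By the BK inequality, the probability in question is at most
\[
\sum_{z:\,h(z)\le h(x)}T(x,z)\,\pi_p\bigl(z,t+h(x)-h(z)\bigr)\le Cq^{-\alpha t}\sum_{z:\,h(z)\le h(x)}T(x,z)\,q^{\alpha(h(z)-h(x))}.
\]
The last sum is at most $C\M(T_p)$ because $\alpha\ge1/2$.
\end{proof}

The factor $\M(T_p)$ diverges as $p\nearrow p_t$. The next lemma removes it for paths that spend little time near the height at which they end.

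\begin{lem}[Gluing]\label{lem:glue}
There is a constant $\delta\in(0,1)$ with the following property. Let $p\in[p_t/2,p_t)$, $x\in V$, $h(x)\le b\le b'$ and $\ell\ge1$. Call a self-avoiding path $\zeta$ from $x$ to $L_{b'}$ \textbf{admissible} if at most $\ell$ of its vertices lie outside $V_b$ and
\[
\sum_{z\in\zeta\cap V_b}q^{-(b'-h(z))/4}\le\delta .
\]
Then $\pr_p(\text{some admissible path is open})\le C\ell\,q^{-\alpha(b'-h(x))}$.
\end{lem}
\begin{proof}
For $s\in\bR$, let $U_s:=\{h\ge s\}$, and let $K^s$ be the union of the clusters that meet $U_s$. Call an oriented edge $(z',z)$ with $z\notin V_b$ a \emph{junction} if the following hold after this edge is deleted:
\begin{itemize}
\item $z\lra U_s$ and $x\not\lra U_s$;
\item $x$ is joined to $z'$ by an open self-avoiding path that has fewer than $\ell$ vertices outside $V_b$.
\end{itemize}
Whether an edge is a junction does not depend on its own state.

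There are at most $\ell$ open junctions, and there are none unless $x\in K^s$. Indeed, every open self-avoiding path from $x$ to $U_s$ crosses every open junction in its given direction. Fix one such path and let $(z',z)$ be the last junction on it. Replace the part before $z'$ by the path from the definition of a junction. The result is again an open self-avoiding path from $x$ to $U_s$, so all other open junctions lie on the new part. Their heads are distinct vertices outside $V_b$, so there are at most $\ell-1$ of them. Consequently
\begin{equation}\label{eq:junction}
\pr(\text{there is a closed junction})\le\frac{1-p}{p}\,\E[\#\text{open junctions}]\le\frac{\ell}{p}\,\pr(x\in K^s).
\end{equation}

Let $\omega$ and $\omega'$ be independent. Let $\mathcal A$ be the event that $\omega'$ contains an open admissible path. On $\mathcal A$, let $\zeta$ be the first such path in a fixed enumeration, and let $y$ be its last vertex. Suppose that $K^s(\omega)$ contains $y$ and contains no vertex of $\zeta\cap V_b$. Then the edge by which $\zeta$ first enters $K^s(\omega)$ is a closed junction for the configuration $\omega''$ of Observation~\ref{obs:switch}. So \eqref{eq:junction} yields
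\begin{equation}\label{eq:glues}
\E_{\omega'}\Bigl[\mathbf 1_{\mathcal A}\Bigl(\pr_\omega(y\in K^s)-\sum_{z\in\zeta\cap V_b}\pr_\omega(z\in K^s)\Bigr)\Bigr]\le\frac{\ell}{p}\,\pr(x\in K^s).
\end{equation}

Fix $\lambda\in(1/4,\alpha)$ and put
\[
f(z):=\E\bigl[q^{\lambda\sup h(K_z)}\bigr]=\int_{\bR}\pr(z\in K^s)\,d(q^{\lambda s}).
\]
This is finite by Lemma~\ref{lem:climb}. The function $q^{-\lambda h(z)}f(z)$ is constant on orbits, and $f(z')\ge pf(z)$ for neighbors $z,z'$ by the Harris inequality. Hence
\[
c_1f_0\le q^{-\lambda h(z)}f(z)\le f_0\qquad\text{for all }z,
\]
where $f_0\in(0,\infty)$ may depend on $p$ and $\lambda$, but $c_1\in(0,1)$ does not. Set $\delta:=c_1q^{-\alpha}/2$. For an admissible path $\zeta$ ending at $y$,
\[
f(y)-\sum_{z\in\zeta\cap V_b}f(z)\ge f_0q^{\lambda b'}(c_1q^{-\lambda}-\delta)\ge\delta f_0q^{\lambda b'} .
\]
Integrating \eqref{eq:glues} against $d(q^{\lambda s})$ now gives $\pr(\mathcal A)\,\delta f_0q^{\lambda b'}\le(\ell/p)f_0q^{\lambda h(x)}$. Cancel $f_0$ and let $\lambda\nearrow\alpha$.
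\end{proof}

\subsection{Endpoint maps}
We next construct a local rule that climbs at nearly the optimal cost $\alpha$. The symbol $\dagger$ stands for failure.

\begin{lem}\label{lem:maps}
Let $\eta:=1/100$. There are $p_0\in[p_t/2,p_t)$ and positive integers $n,\ell$ such that the following holds with $u:=q^{-(\alpha+\eta)n}$. For $p\in[p_0,p_t)$, $b\in\bR$ and $y\in L_b$, one can define $\phi_b(y)\in L_{b+n}\cup\{\dagger\}$ with these properties.
\begin{enumerate}
\item\label{map1} The value $\phi_b(y)$ is a function of independent auxiliary randomness attached to $(b,y)$, and of those edges in the ball of radius $\ell$ around $y$ whose higher endpoint lies in $V_{b+n}\setminus V_b$.
\item\label{map2} If $\phi_b(y)\ne\dagger$, then $\phi_b(y)$ is joined to $y$ by an open path of length at most $\ell$ that meets $V_b$ only at $y$.
\item\label{map3} We have $\pr(\phi_b(y)\ne\dagger)=u$ for all $y$, and $\sum_{y\in L_b}\pr(\phi_b(y)=z)\le1/u$ for all $z\in L_{b+n}$.
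\end{enumerate}
\end{lem}
\begin{proof}
Choose $p_0\in[p_t/2,p_t)$ with $\alpha(p_0)<\alpha+\eta$. Then $p_0^2\,\pi_{p_0}(n-2)>u$ for all large $n$. Let $\mathcal Z(x)$ be the set of endpoints of the open paths from $x$ of length at most $\ell-2$ that stay in $\{h\ge h(x)\}$ and stop on first entering $\{h\ge h(x)+n-2\}$. Given a large $n\ge3$, choose $\ell$ so that $p^2\,\pr_p(\mathcal Z(x)\ne\emptyset)\ge u$ for all $x$ and all $p\ge p_0$. This is possible because there are finitely many orbits and the event is increasing.

Given $y\in L_b$, proceed as follows, and fail if any requirement is not met.
\begin{itemize}
\item Pick a uniform ascending edge $(y,x)$ and require that it be open.
\item Require that $\mathcal Z(x)\ne\emptyset$, and pick a uniform $z\in\mathcal Z(x)$. Note that $b+n-2<h(z)<b+n$.
\item If $z\in L_{b+n}$, output $z$. Otherwise pick a uniform ascending edge $(z,z')$, require that it be open, and output $z'\in L_{b+n}$.
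\end{itemize}
The three stages examine disjoint sets of edges, so the probability of success is at least $u$. Reduce it to exactly $u$ by an independent coin toss. This defines $\phi_b(y)$, and properties \eqref{map1} and \eqref{map2} hold.

It remains to bound the column sums. Let $Q(y,\cdot)$ be the law of $z$ given that the first two stages succeed, and let $Q'(z,\cdot)$ be the law of the head of a uniform ascending edge from $z$. Both kernels are invariant and stochastic, and neither depends on $b$. The third stage succeeds with conditional probability at least $p$, so
\[
\pr(\phi_b(y)=\cdot\,)\le\frac up\,(Q+QQ')(y,\cdot)\qquad\text{on }L_{b+n}.
\]
The kernel $Q+QQ'$ raises the height by at most $n+1$. By \eqref{eq:column}, the column sums in \eqref{map3} are at most $C_1q^nu$, where $C_1$ does not depend on $n$ or $\ell$. Take $n$ so large that $C_1\le q^{2\eta n}$. Then $C_1q^nu^2\le q^{(1-2\alpha)n}\le1$.
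\end{proof}

\subsection{The self-improving inequality}
\begin{proof}[Proof of Theorem~\ref{thm:half}]
Fix $p_0,n,\ell,u$ as in Lemma~\ref{lem:maps}. They depend only on $(G,\Gamma)$, so constants may depend on them. By monotonicity and left-continuity, it suffices to bound $D$ uniformly over $p\in[p_0,p_t)$. Fix such a $p$. Choose $x$ and $b=h(x)+t$ with
\[
a:=a_p(x,b)\ge\tfrac12Dq^{-t/2},
\]
and write $A=A(x,b)$ and $W=W(x,b)$.

\emph{Truncation.} Lemma~\ref{lem:moments} gives $\E[|A|^2]\le CD^3a$ and $\E W\le CD^2a$. Let $\Theta:=C_2D^5$ with a large constant $C_2\ge1$. By the Cauchy--Schwarz and Markov inequalities,
\[
\E\bigl[|A|;\,W>\Theta\bigr]\le\bigl(\E[|A|^2]\,\E W/\Theta\bigr)^{1/2}\le a/2 .
\]
Let $k$ be the least positive integer with $q^{-kn/4}\Theta\le\delta$. Then
\begin{equation}\label{eq:k}
k\le C\log(2D),\qquad q^{kn}\le CD^{20},\qquad u^k\le q^{-kn/2}\le D^{-10}.
\end{equation}

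\emph{Trajectories.} For $y\in L_b$, set $Y_0(y):=y$ and $Y_{i+1}(y):=\phi_{b+in}(Y_i(y))$, with $\dagger$ absorbing. The maps used at different steps are independent of each other and of $(A,W)$. For $z\in L_{b+in}$, define a finitely supported function on $L_b$ by
\[
\mu_{i,z}(y):=\pr(Y_i(y)=z).
\]
Lemma~\ref{lem:maps}\eqref{map3} gives $\sum_z\mu_{i,z}(y)=u^i$ and $\sum_y\mu_{i,z}(y)\le u^{-i}$. Therefore
\begin{equation}\label{eq:l2}
\sum_y\mu_{i,z}(y)^2\le1 .
\end{equation}
Let $Z$ be the number of $y\in A$ with $Y_k(y)\ne\dagger$ if $W\le\Theta$, and let $Z:=0$ otherwise. Then $\E Z\ge u^ka/2$.

\emph{Second moment.} Two trajectories move independently until the first time $i$ at which they are within distance $2\ell$ of each other. Given that this happens at a time $i<k$, both survive to time $k$ with probability at most $u^{k-i}$. Hence, for $y,y'\in L_b$,
\[
\pr\bigl(Y_k(y)\ne\dagger,\ Y_k(y')\ne\dagger\bigr)\le u^{2k}+\sum_{i=0}^{k-1}u^{k-i}\sum_{\dist(z,z')\le2\ell}\mu_{i,z}(y)\mu_{i,z'}(y').
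\]
Summing over $y,y'\in A$ and using that the degrees are bounded, we get
\begin{equation}\label{eq:Z2}
\E[Z^2]\le u^{2k}\,\E[|A|^2]+C\sum_{i=0}^{k-1}u^{k-i}\sum_z\E\bigl[\mu_{i,z}(A)^2\bigr].
\end{equation}
Apply Lemma~\ref{lem:tight} to $\mu=\mu_{i,z}$ on the graph induced by $V_b$. By the symmetry of $T^{V_b}$ and \eqref{eq:l2},
\[
\sigma^2=\sum_{y,y'\in L_b}\mu(y)\mu(y')T^{V_b}(y,y')\le\sum_{y\in L_b}\mu(y)^2a_p(y,b)\le D .
\]
It follows that
\[
\sum_z\E\bigl[\mu_{i,z}(A)^2\bigr]\le11\sqrt D\,\sum_z\E\,\mu_{i,z}(A)=11\sqrt D\,u^ia .
\]
By \eqref{eq:k}, the first term in \eqref{eq:Z2} is at most $Cu^ka$. So $\E[Z^2]\le Ck\sqrt D\,u^ka$, and
\begin{equation}\label{eq:lower}
\pr(Z>0)\ge\frac{(\E Z)^2}{\E[Z^2]}\ge\frac{c\,u^ka}{k\sqrt D}.
\end{equation}

\emph{Comparison.} Suppose that $Z>0$. Follow an open self-avoiding path in $V_b$ from $x$ to a vertex $y\in A$ whose trajectory survives. Then follow the $k$ paths from Lemma~\ref{lem:maps}\eqref{map2}, and erase the loops. This gives an open self-avoiding path $\zeta$ from $x$ to $L_{b'}$, where $b':=b+kn$. It has at most $k\ell$ vertices outside $V_b$, and
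\[
\sum_{z\in\zeta\cap V_b}q^{-(b'-h(z))/4}\le q^{-kn/4}W\le\delta .
\]
So Lemma~\ref{lem:glue}, with $k\ell$ in place of $\ell$, gives $\pr(Z>0)\le Ck\,q^{-\alpha(t+kn)}$. Combining this with \eqref{eq:lower}, \eqref{eq:k} and $\alpha\ge1/2$, we obtain
\[
\tfrac12D\le q^{t/2}a\le Ck^2\sqrt D\,q^{\eta kn}\le C\log^2(2D)\,D^{7/10}.
\]
Since $D$ is finite, this forces $D\le C$.
\end{proof}

\subsection{The weight of a cluster at $p_t$}
\begin{proof}[Proof of Theorem~\ref{thm:crit}\eqref{crit1}]
Let $p=p_t$. Then $D\le C$ by Theorem~\ref{thm:half}.

For the upper bound, write $s=q^t$ and $b=h(o)+t$. If $A(o,b)$ is empty, then $K_o$ is the cluster of $o$ in $V_b$. Markov's inequality and \eqref{eq:bulk} give
\[
\pr(\w^o(K_o)\ge s)\le a(o,b)+Cq^{-t}\sum_{i\ge0}(i+1)\,q^{(i-t)/2}\,q^{t-i}\le Cq^{-t/2}.
\]

For the lower bound we claim that $\varphi(j)\ge1$ for every $j\ge2$. Let $t\ge j$, and cut a path from $x$ to $L_{h(x)+t}$ at its first vertex in $L_{h(x)+j}$. The BK inequality gives
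\[
\varphi(t)\le\varphi(j)\sup_{t'\ge t-j}\varphi(t').
\]
If $\varphi(j)<1$, then $\varphi$, being bounded, decays exponentially. By \eqref{eq:Hm} and \eqref{eq:peak} this gives $\M(T_{p_t})\le\M(H)^2<\infty$, contradicting \eqref{eq:diverge}. The claim follows.

So for each $j\ge2$ there is $x\in\{o_1,\dots,o_\nu\}$ with $a(x,h(x)+j)\ge q^{-j/2}$. By Lemma~\ref{lem:moments} and the Cauchy--Schwarz inequality, $A(x,h(x)+j)$ is nonempty with probability at least $cq^{-j/2}$. On this event $\w^o(K_x)\ge cq^j$. The Harris inequality lets us replace $K_x$ by $K_o$ at the cost of a constant factor.
\end{proof}

\section{Bridges and $\ell^2$ boundedness}\label{sec:bridge}

In this section $\Gamma$ is nonunimodular and $G$ is $\w$-nonamenable. We prove the following.

\begin{thm}\label{thm:gap}
We have $\|T_{p_t}\|<\infty$. Consequently $p_t<\ptt$.
\end{thm}

Throughout the section $p\in[p_t/2,p_t)$. By \eqref{eq:pt<1}, $p$ is bounded away from both $0$ and $1$.

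For an invariant kernel $F$, let $F^{(t)}$ be its restriction to the pairs with $h(y)-h(x)=t$. Only countably many $t$ occur. Define the \textbf{graded norm}
\[
\N(F):=\sum_t\|F^{(t)}\| .
\]
It is increasing, countably subadditive and submultiplicative. Moreover $\N(F^*)=\N(F)$, and $\|F\|\le\N(F)\le\M(F)$ by Lemma~\ref{lem:mass}.

\subsection{Single-exit bridges}
Recall the orbit $O$ from Lemma~\ref{lem:height}. Let $x,y\in O$ with $h(y)\ge h(x)+1$. Consider the open paths from $x$ that stay in $\{h\ge h(x)\}$ and stop on first entering $\{h>h(y)-1\}$. We write $x\Rightarrow y$ if there is such a path and all such paths end at $y$. This event is determined by the set
\[
E(x,y):=\bigl\{\{v,v'\}\in E:\ h(x)\le\min\{h(v),h(v')\}\le h(y)-1\bigr\}.
\]
We call $x\Rightarrow y$ \textbf{irreducible} if there is no $z\in O$ with $x\Rightarrow z\Rightarrow y$. This is also determined by $E(x,y)$. Define two invariant kernels, supported on $O\times O$, by
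\[
S(x,y):=\pr(x\Rightarrow y),\qquad I(x,y):=\pr(x\Rightarrow y\text{ and it is irreducible}).
\]

\begin{lem}\label{lem:renewal}
We have $S\le\sum_{k\ge1}I^k\le T$. Consequently $\M(I)<1$.
\end{lem}
\begin{proof}
A \emph{chain} from $x$ to $y$ is a sequence $x=x_0\Rightarrow x_1\Rightarrow\dots\Rightarrow x_k=y$ of irreducible steps. The sets $E(x_{i-1},x_i)$ are disjoint, so $I^k(x,y)$ is the expected number of chains with $k$ steps. Every step raises the height by at least $1$. So if $x\Rightarrow y$, then repeated splitting produces a chain. This gives the first inequality.

For the second, it suffices to show that there is at most one chain from $x$ to $y$. By induction it is enough to consider the first steps $x\Rightarrow z$ and $x\Rightarrow z'$ of two chains, with $h(z)\le h(z')$, and to show that $z=z'$. Take an open path from $x$ to $z$ in $\{h\ge h(x)\}$ whose vertices before $z$ have height at most $h(z)-1$.

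If $h(z)>h(z')-1$, then this path first enters $\{h>h(z')-1\}$ at $z$. Hence $z=z'$.

Suppose instead that $h(z)\le h(z')-1$. The rest of the first chain gives an open path from $z$ to $y$ in $\{h\ge h(z)\}$. This path enters $\{h>h(z')-1\}$, because $h(y)\ge h(z')$. Any open path from $z$ in $\{h\ge h(z)\}$ that stops on first entering this set can be prefixed by the path from $x$ to $z$, and so it ends at $z'$. Thus $z\Rightarrow z'$, which contradicts the irreducibility of $x\Rightarrow z'$.

Finally, $\sum_{k\ge1}\M(I)^k\le\M(T)<\infty$ by Lemma~\ref{lem:mass}\eqref{mass1}.
\end{proof}

The next lemma is the only place where nonamenability is used.

\begin{lem}\label{lem:pattern}
There is an invariant kernel $\Pi$ on $O$, of finite range and independent of $p$, such that $\N(\Pi)<\M(\Pi)<\infty$ and $S\ge c\,\Pi$.
\end{lem}
\begin{proof}
Let $P$ be the adjacency matrix of the graph on $O$ in which distinct vertices are joined when their distance in $G$ is at most $2r_0+1$. This graph is connected, transitive and $\w$-nonamenable \cite[Lemma 3.10]{BLPS99}. On such a graph, the random walk with transition probabilities $P(x,y)\sqrt{\w^x(y)}/\M(P)$ has spectral radius less than $1$, by the weighted Kesten criterion \cite[Theorem 3.5]{TT25}. Its transition operator on $\ell^2(O,\w^o)$ is unitarily equivalent to $P/\M(P)$. Hence $\|P\|<\M(P)$.

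If $k_0$ different height differences occur in $P$, then at most $(n+1)^{k_0}$ occur in $P^n$. So we can fix $n$ with
\[
\N(P^n)\le(n+1)^{k_0}\|P\|^n<\M(P)^n=\M(P^n).
\]
Let $m$ be a multiple of $m_0$ with $m\ge n(2r_0+1)+1$. Let $P_\uparrow(x,y)$ be the indicator that $x,y\in O$ and that there is an ascending path of length $m$ from $x$ to $y$. Put $\Pi:=P_\uparrow P^nP_\uparrow$. Then
\[
\N(\Pi)\le\M(P_\uparrow)^2\,\N(P^n)<\M(\Pi).
\]
If $\Pi(x,y)>0$, then by the choice of $m$ there is a self-avoiding path of bounded length from $x$ to $y$ whose vertices before $y$ have heights in $[h(x),h(y)-1]$. With probability at least $c$, this path is open and all other edges touching it are closed. In that case $x\Rightarrow y$. Since $\Pi$ is bounded, $S\ge c\,\Pi$.
\end{proof}

\begin{prop}\label{prop:S}
We have $\N(S)\le C$.
\end{prop}
\begin{proof}
Let $J:=(\Id_O+I)/2$. Then $\M(J)\le1$ by Lemma~\ref{lem:renewal}. Let the integer $k$ bound the height differences that occur in $\Pi$. A chain between two such heights has at most $k$ steps. Hence
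\[
c\,\Pi\le\sum_{i=1}^kI^i\le2^kJ^k,
\]
so that $J^k\ge c_2\Pi$ for a constant $c_2>0$. Applying $\N\le\M$ to the nonnegative kernel $J^k-c_2\Pi$, we get
\[
\N(J^k)\le c_2\N(\Pi)+\M(J^k)-c_2\M(\Pi)\le1-\theta,\qquad\theta:=c_2\bigl(\M(\Pi)-\N(\Pi)\bigr)>0 .
\]
Since $\N(J)\le1$, it follows that $\sum_{i\ge0}\N(J^i)\le k/\theta$. Finally, $\sum_{i\ge0}J^i=2\sum_{i\ge0}I^i\ge S$.
\end{proof}

\subsection{Arbitrary bridges}
For $h(x)\le h(y)$, the \textbf{slab} of the pair $(x,y)$ is $\{h(x)\le h\le h(y)\}$. Let $B(x,y)$ be the probability that $x\lra y$ in this slab. Put $B(x,y):=0$ if $h(x)>h(y)$.

\begin{prop}\label{prop:B}
We have $\N(B)\le C$.
\end{prop}
\begin{proof}
Let $r$ be as in Lemma~\ref{lem:connect}, and let $R(x,y):=\mathbf 1(\dist(x,y)\le r)$. Let $B_O(x,y):=\mathbf 1(x\in O)B(x,y)$. Extend a crossing of a slab at the bottom by the path from Lemma~\ref{lem:connect}\eqref{con2}, and at the top by $r$ ascending steps. The Harris inequality gives $B\le p^{-2r}RB_OR$. Hence
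\begin{equation}\label{eq:BO}
\N(B)\le C\,\N(B_O).
\end{equation}
For $x\in O$, let $K(x,y)$ be the cluster of $x$ in the slab of $(x,y)$. Fix an integer $k\ge1$, and write $B_O=B'+B''$, where
\[
B'(x,y):=\pr\bigl(y\in K(x,y),\ |K(x,y)\cap L_{h(y)}|\le k\bigr).
\]

We first bound $B'$. Let $\zeta$ be the path from $y$ to some $y'\in O$ given by Lemma~\ref{lem:connect}\eqref{con3}. Condition on the edges inside the slab, and suppose that the event defining $B'(x,y)$ occurs. At most $C(k+r)$ edges touch $K(x,y)\cup\zeta$ and have an endpoint higher than $h(y)$. They include all edges of $\zeta$, and none of them lies inside the slab. Require that those in $\zeta$ be open and that the others be closed. Then the cluster of $x$ in $\{h\ge h(x)\}$ is $K(x,y)\cup\zeta$, so $x\Rightarrow y'$. Thus $B'\le C_kSR$, where $C_k$ does not depend on $p$. Proposition~\ref{prop:S} gives $\N(B')\le C\,C_k$.

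We now bound $B''$. Let $U$ be the slab of $(x,y)$. By Markov's inequality and \eqref{eq:tree},
\[
B''(x,y)\le\frac1k\sum_{z\in U}T^U(x,z)\,H(z,y)\,a(z,h(y)).
\]
Cutting a path from $x$ to $z$ at a highest vertex gives $T^U(x,z)\le\sum_{v\in U}B(x,v)H(z,v)$. If $h(y)-h(z)\in(i-1,i]$, then $h(v)-h(z)\le i$, and $a(z,h(y))\le Cq^{-i/2}$ by Theorem~\ref{thm:half}. Therefore
\[
B''\le\frac Ck\sum_{i\ge0}q^{-i/2}\,B\Bigl(\sum_{m\le i}H_m^*\Bigr)H_i .
\]
By \eqref{eq:Hm} and Theorem~\ref{thm:half}, $\N(H_m)\le C$ for every $m$. So $\N(B'')\le(C/k)\,\N(B)$.

Substituting both bounds in \eqref{eq:BO} yields
\[
\N(B)\le C\,C_k+\frac Ck\,\N(B),
\]
where $C$ does not depend on $k$. Since $\N(B)\le\M(T_p)<\infty$, taking $k\ge2C$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
We use the Hammersley--Welsh decomposition. Consider an open self-avoiding path from $y$ to $x$ in $V_{h(y)}$. Let $z_1$ be its last vertex of minimal height. As long as $z_i\ne x$, let $z_{i+1}$ be the last vertex of maximal height (for odd $i$) or of minimal height (for even $i$) on the part of the path after $z_i$.

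The points $y,z_1,z_2,\dots$ cut the path into edge-disjoint segments, and each segment stays between the heights of its two ends. The numbers $t_i:=|h(z_{i+1})-h(z_i)|$ are positive and strictly decreasing. By the BK inequality,
\[
H^*\le B^*\sum_{k\ge0}\ \sum_{t_1>\dots>t_k>0}B^{(t_1)}\bigl(B^{(t_2)}\bigr)^*B^{(t_3)}\cdots,
\]
where each product has $k$ factors. Hence
\[
\|H\|\le\|B\|\prod_{t>0}\bigl(1+\|B^{(t)}\|\bigr)\le\N(B)\,e^{\N(B)}.
\]
By \eqref{eq:peak} and Proposition~\ref{prop:B}, $\|T_p\|\le\|H\|^2\le C$ for all $p\in[p_t/2,p_t)$. Left-continuity and monotone convergence give $\|T_{p_t}\|\le C$. Then $p_t<\ptt$ by \eqref{eq:sprinkle} and \eqref{eq:pt<1}.
\end{proof}

\section{Percolation phase transitions}\label{sec:trans}

\subsection{Comparison of $p_t$ and $p_h$}
In this subsection $\Gamma$ is any closed quasi-transitive group. Let $\Gamma'$ be the kernel of the homomorphism $\gamma\mapsto\w^o(\gamma o)$. It contains every vertex stabilizer. So it is closed and induces the same function $\w$. We call its orbits \textbf{levels}. As in \cite{TT25}, a finite union of levels is a \textbf{slice}. The function $\w^o$ takes finitely many values on a slice, so every infinite subset of a slice is heavy.

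\begin{prop}\label{prop:mf}
If $p<p_1<p_h$ and $\|T_{p_1}\|<\infty$, then
\[
\M(T_p)\le\frac{4\nu^2\|T_{p_1}\|^4}{p_1-p}.
\]
\end{prop}
\begin{proof}
Let $U$ be a slice. For a $\Gamma'$-invariant kernel $F$ on $U$, define $\wh F$ as in Section~\ref{sec:prelim}, but indexed by the levels in $U$. Lemma~\ref{lem:mass}\eqref{mass1} holds for these matrices by the same proof.

Write $\tau_p:=T_p^U$, and let $\Lambda(p)$ be the largest eigenvalue of the nonnegative symmetric matrix $\wh{\tau_p}$. This matrix is finite for $p\le p_1$. Indeed, the components of the graph induced by $U$ are quasi-transitive, they fall into finitely many isomorphism classes, and each has critical probability at least $p_h$. On a quasi-transitive graph the expected size of a cluster is finite below the critical probability \cite{AV08}.

Fix $p<p_1$, and write $\tau=\tau_p$ and $\Lambda=\Lambda(p)$. Take two independent configurations on $U$. Let $Y$ be the number of vertices shared by the cluster of $x$ in the first and the cluster of $y$ in the second. Put $Q(x,y):=\pr(Y>0)$. Then $\E Y=(\tau^2)(x,y)$, and applying \eqref{eq:tree} in each configuration gives
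\[
\E[Y^2]\le(\tau F\tau)(x,y),\qquad\text{where } F(z,z'):=\bigl((\tau^2)(z,z')\bigr)^2 .
\]
The matrix $\wh F$ is symmetric. Its row sums are at most the tilted mass of the kernel $((T_{p_1}^2)(z,z'))^2$ on $V$. By Lemma~\ref{lem:mass}\eqref{mass3}, this mass is at most $\kappa:=\nu\|T_{p_1}\|^4$. So $\|\wh F\|\le\kappa$.

Let $v$ be a nonnegative unit eigenvector of $\wh\tau$ with eigenvalue $\Lambda$. Since $\tau^2\le\sqrt{Q\cdot(\tau F\tau)}$ entrywise, the Cauchy--Schwarz inequality gives
\[
\Lambda^4=\langle v,\wh{\tau^2}v\rangle^2\le\langle v,\wh Qv\rangle\,\langle v,\wh\tau\wh F\wh\tau v\rangle\le\langle v,\wh Qv\rangle\,\kappa\Lambda^2 .
\]
That is, $\langle v,\wh Qv\rangle\ge\Lambda^2/\kappa$.

By Observation~\ref{obs:switch}, applied to the cluster of $x$, the quantity $Q(x,y)$ is at most the probability that in a single configuration on $U$ the clusters of $x$ and $y$ are equal or adjacent. Raising the parameter by $s$ joins two adjacent clusters with probability at least $s$. Thus $\tau_{p+s}\ge\tau+s(Q-\tau)$. Testing against $v$ gives
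\[
\Lambda(p+s)\ge\Lambda+s\bigl(\Lambda^2/\kappa-\Lambda\bigr)\qquad\text{for }0<s\le p_1-p .
\]
In particular, if $\Lambda\ge2\kappa$ and $s=2\kappa/\Lambda\le p_1-p$, then $\Lambda(p+s)\ge2\Lambda$. If $\Lambda(p)>4\kappa/(p_1-p)$, this doubling can be repeated indefinitely without reaching $p_1$, which contradicts $\Lambda(p_1)<\infty$. Hence, for every slice,
\begin{equation}\label{eq:Lambda}
\Lambda(p)\le\frac{4\kappa}{p_1-p}.
\end{equation}

Finally, let $T_{p,m}(x,y)$ be the probability that $x$ and $y$ are joined by an open path in $G$ of length at most $m$. The levels are the sets $g\Gamma'o_i$, with $1\le i\le\nu$ and $g$ in the countable abelian group $\Gamma/\Gamma'$. Let $U$ be the union of these levels over all $i$ and over $g$ in a F{\o}lner set of $\Gamma/\Gamma'$. For all but an arbitrarily small fraction of these $g$, the $m$-neighborhood of $\bigcup_ig\Gamma'o_i$ lies in $U$. Testing $\wh{\tau_p}$ against the constant vector and using \eqref{eq:Lambda} therefore gives $\M(T_{p,m})/\nu\le4\kappa/(p_1-p)$. Let $m\to\infty$.
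\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem~\ref{thm:min}]
Proposition~\ref{prop:mf} shows that $\chi_p<\infty$ for every $p<\min\{p_h,\ptt\}$. So $p_t\ge\min\{p_h,\ptt\}$. The reverse inequality is part of \eqref{eq:order}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:gap} gives $p_t<\ptt$. Theorem~\ref{thm:min} then forces $p_t=p_h$, and $\ptt\le p_u$ by \eqref{eq:order}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dich}]
Suppose that $G$ is $\w$-nonamenable. If $\Gamma$ is nonunimodular, apply Theorem~\ref{thm:main}. If $\Gamma$ is unimodular, then $\w\equiv1$. In that case $G$ is nonamenable and $p_c=p_t=p_h$, so Theorem~\ref{thm:OAI} applies.

If $G$ is $\w$-amenable, then $p_h=p_u$ by \cite[Corollary 6.3]{TT25}. Hence $\ptt\le p_h$, and $p_t=\ptt$ by Theorem~\ref{thm:min}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}\eqref{crit2}]
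Since $p_h=p_t$, the tail estimate is part~\eqref{crit1}, and the lower bound on $\chi_p$ follows from \eqref{eq:diverge} and \eqref{eq:pt<1}. For the upper bound, let $p_1\nearrow p_h$ in Proposition~\ref{prop:mf} and use that $\|T_{p_h}\|<\infty$.
\end{proof}

\section{Questions and further directions}\label{sec:next}

\subsection{The weighted-amenable case}
Corollary~\ref{cor:dich} leaves one comparison undecided for $\w$-amenable graphs. For a regular tree with a fixed end, $p_t<p_h$. For its product with an infinite amenable Cayley graph, $p_t=p_h$ \cite{HP24}.

\begin{ques}
Which $\w$-amenable nonunimodular transitive graphs satisfy $p_t=p_h$, or equivalently $\ptt=p_u$?
\end{ques}

\subsection{The length of the phase}
The constant in Theorem~\ref{thm:half} depends on the parameters chosen in Lemma~\ref{lem:maps}, over which we have no quantitative control. So the proof gives no explicit lower bound on $p_u-p_h$.

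\begin{ques}
For transitive graphs, is $\ptt-p_h$ bounded below by a positive function of the degree and the weighted Cheeger constant?
\end{ques}

\end{document}
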